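\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\jj}{\mathsf{j}}
\newcommand{\git}{/\!/}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gen}{Gen}
\DeclareMathOperator{\Ch}{Ch}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[subsection]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\title[Graded unitarity and finite generation]{Graded unitarity of vertex algebras and a universal bound on their generators}
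\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
First, we prove a dichotomy for all graded unitary vertex operator algebras, the class that axiomatizes those coming from four-dimensional $\mathcal N=2$ superconformal field theories. Either the associated graded vertex Poisson algebra has an infinite tower of generators of a single $R$-charge, or it is generated by the conformal vector and elements of weight less than $(9-c)/8$, where $c$ is the central charge. Second, we exclude the towers for every conformal gauge theory with connected semisimple gauge group $G$. This gives an effective finite generation theorem for the cohomology of the non-reductive group $G[[z]]$. Third, we describe the spectrum of this cohomology ring in terms of arcs.
\end{abstract}

\maketitle

\section{Introduction}

The theory of associated varieties of vertex algebras rests on finite strong generation. For the affine vertex algebras and $W$-algebras studied in \cite{Ara15}, generators are known from the outset. The situation is different for the vertex algebras attached to four-dimensional $\mathcal N=2$ superconformal field theories \cite{BLL}, whose associated varieties are expected to be the Higgs branches \cite{BR}. For them finite generation is itself a conjecture. In this article we give a general mechanism that forces it, and obtain three results.

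The first concerns an arbitrary \emph{graded unitary} vertex operator algebra $V$. This notion was introduced in \cite{ABLR} to express four-dimensional unitarity. Such a $V$ has a second grading, the $R$-charge, and a commutative limit $\gr V$, which is a differential algebra. Its central charge $c$ is not positive. Put
\begin{align}\label{eq:hc}
h_c=\frac{5-c+\sqrt{(1-c)(25-c)}}{16}<\frac{9-c}{8}.
\end{align}
We show that a generator of $\gr V$ of weight $h>h_c$, other than the conformal vector $\omega$, forces further generators of the same charge in all the weights $h+2,h+4,\dots$. Hence, if $\gr V$ has finitely many generators of each charge, then
\begin{align}\label{eq:main}
\text{$\gr V$ is generated by $\omega$ and elements of weight at most $h_c$}
\end{align}
(Theorem \ref{Th:main}). In particular $V$ is finitely strongly generated, in weights bounded in terms of $c$ alone. The bound is attained, and the hypothesis cannot be dropped (Remark \ref{Rem:sharp}).

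The second is that the hypothesis holds for gauge theories. Let $G$ be a connected semisimple group and $M$ a symplectic $G$-module such that
\begin{align}\label{eq:anomaly}
\tr_M(xy)=2\tr_\g(\ad x\ad y)\qquad(x,y\in\g).
\end{align}
Let $\mu$ be the moment map, $Y=\mu^{-1}(0)$, and $V(G,M)$ the relative BRST reduction of the $\beta\gamma$-system on $M$. Then $\gr V(G,M)$ is the cohomology of $G[[z]]$ with coefficients in the Koszul complex of the arc space $Y_\infty$. We prove that it satisfies \eqref{eq:main} with
\begin{align*}
h_c<\frac98+\frac{\dim M}{16}+\frac{\dim G}{4}
\end{align*}
(Theorem \ref{Th:gauge}). No flatness of $\mu$ or vanishing of cohomology is assumed. This is stronger than finite strong generation of $V(G,M)$. The statement for $\gr V$ already fails for the $\Z/2$-orbifold of a $\beta\gamma$-system, which is finitely strongly generated. As a special case, the ring
\begin{align*}
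H^\bullet(\g\otimes\C[z]\otimes\Lambda[\theta_1,\theta_2],\g)
\end{align*}
is a finitely generated differential algebra for every semisimple $\g$ (Corollary \ref{Co:invariants}). Its analogue with one odd variable was computed in \cite{FGT}.

The third is a Nullstellensatz: every closed point of $\Spec\gr V(G,M)$ comes from an arc in $Y$ (Theorem \ref{Th:null}). Restricting to the points fixed by translation, one recovers the associated variety as $Y\git G$ (Corollary \ref{Co:variety}), as predicted in \cite{BR}. This is the counterpart for reductive groups of the formula for the Drinfeld--Sokolov reduction in \cite{Ara15}. Generators or associated varieties have been determined for several families. See \cite{Ara18} for class $\mathcal S$ in genus zero, \cite{ADS} for families including superconformal QCD, \cite{AKM,He} for $\mathcal N=4$ theories of type $A$, and \cite{AFM} for tori.

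We do not prove the conjecture of \cite{BR} for theories without a Lagrangian. For these we obtain \eqref{eq:main} under the stated hypothesis, but we do not determine the associated variety.

\smallskip

The proof of \eqref{eq:main} rests on one identity for the norm of a vector of level two (Proposition \ref{Pro:identity}). Positivity of norms of particular fields of small weight has been used before to bound central charges \cite{BLL,LRS,BK}. The new point is that the orthogonal complement of the decomposable elements is stable under the charge-preserving part of $L_{-2}$, so that the argument applies in every weight.

To exclude the towers we regard the dual of $\gr V(G,M)$ as a family of coherent sheaves on the symmetric powers of the line, and show that the generators are supported on the small diagonals. This uses a K\"unneth formula for current algebras, which is a level zero form of Teleman's factorization theorem \cite{Tel}. We give a short proof, following his idea of letting the loop group act. The Hodge theory of the BRST complex and its formality are due to Beem and Garner \cite{BG}, extending \cite{FGZ} and \cite{DGMS}. We reprove the parts we need.

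\subsection*{Notation}
The ground field is $\C$, and we omit the prefix ``super''. Our vertex operator algebras have the form $V=\bigoplus_{h\in\frac12\Z_{\geq0}}V_h$ with $\dim V_h<\infty$ and $V_0=\C\1$. We write $\partial=L_{-1}$, $R_V=V/C_2(V)$ and $X_V=\Spec(R_V)_{\mathrm{red}}$. The group $G$ is connected and semisimple with Lie algebra $\g$. The arc space of a scheme $X$ is $X_\infty$, so that $G_\infty=G[[z]]$.

\section{Graded unitary vertex algebras and their generators}

In \S\ref{ss:def} we state the axioms that we use. The rest of the section proves Theorem \ref{Th:main}.

\subsection{Graded unitarity}\label{ss:def}

\begin{Def}
A vertex operator algebra $V$ is \emph{graded unitary} if it is equipped with a grading $V_h=\bigoplus_{R\in\frac12\Z_{\geq0}}V_{h,R}$, compatible with parity, and a positive definite Hermitian form for which the $V_{h,R}$ are mutually orthogonal, subject to the following conditions.
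\begin{itemize}
\item[(U1)] If $a$ and $b$ have charges $R$ and $R'$, then all components of $a_{(n)}b$ have charge at most $R+R'$, and at most $R+R'-1$ when $n\geq0$.
\item[(U2)] $\1\in V_{0,0}$ and $\omega\in V_{2,1}$.
\item[(U3)] $L_n=L_n^++L_n^0+L_n^-$, where the summands change the charge by $1,0,-1$ and satisfy
\begin{align*}
(L_n^0)^\dagger=L_{-n}^0,\qquad (L_n^\pm)^\dagger=-L_{-n}^\mp.
\end{align*}
\end{itemize}
\end{Def}

These conditions hold for an algebra that is graded unitary in the sense of \cite{ABLR,BG} and whose conformal vector has charge one, as it does for four-dimensional theories. There the Hermitian form is the invariant bilinear form twisted by an antilinear automorphism fixing $\omega$ and by a phase. The phase changes sign when $R$ increases by one, which gives (U3).

By (U1) and (U2) we have $L_n^+=0$ for $n\geq-1$, and so $L_n^-=0$ for $n\leq1$. Thus $L_0$ and $L_{\pm1}$ preserve the charge, and $L_1^\dagger=L_{-1}$. Also $\|\omega\|^2=-\frac c2\|\1\|^2$, so $c\leq0$.

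Let $P=\gr V$ be the space $V$ with the product $ab$ given by the component of $a_{(-1)}b$ of charge $R+R'$. By (U1) it is a commutative associative algebra. The operator $L_{-2}^+$ is multiplication by $\omega$. Put $P_+=\bigoplus_{h>0}P_h$.

\begin{Lem}\label{Lem:der}
For $n\geq-1$, the operator $L_n^0$ is a derivation of $P$ preserving $P_+$.
\end{Lem}

\begin{proof}
We have
\begin{align*}
L_n(a_{(-1)}b)=a_{(-1)}L_nb+\sum_{j=0}^{n+1}\binom{n+1}{j}(L_{j-1}a)_{(n-j)}b.
\end{align*}
By (U1), only the term $j=n+1$ of the sum contributes in charge $R+R'$. Hence $L_n^0$ is a derivation. The vector $L_{-n}\1$ is zero or a multiple of $\partial^{n-2}\omega$, which has charge one. So $L_{-n}^0\1=0$, and the image of $L_n^0$ is orthogonal to $\1$.
\end{proof}

\subsection{The space of generators}\label{ss:gen}

Let $N$ be the orthogonal complement of $P_+^2$ in $P_+$. By Lemma \ref{Lem:der} and (U3),
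\begin{align}\label{eq:stable}
L_{-n}^0N\subset N\qquad(n\geq-1).
\end{align}
Put $\Gen=N\cap\ker L_1$. This is the orthogonal complement of $P_+^2+\partial P_+$ in $P_+$. So it is a minimal space of generators of the differential algebra $P$.

The space $N$ is a unitary module over $\mathfrak{sl}_2=\langle L_{-1},L_0,L_1\rangle$ with positive weights. Hence $N\cong\C[\partial]\otimes\Gen$, that is,
\begin{align}\label{eq:count}
\dim(P_+/P_+^2)_{h,R}=\sum_{k\in\Z_{\geq0}}\dim\Gen_{h-k,R}.
\end{align}

\subsection{A norm identity}

For $v\in\Gen_{h,R}$ set
\begin{align*}
\Phi(v)=L_{-2}^0v-\frac{3}{2(2h+1)}L_{-1}^2v.
\end{align*}

\begin{Pro}\label{Pro:identity}
We have $\Phi(v)\in\Gen_{h+2,R}$. If $v$ is orthogonal to $\omega$, then
\begin{align*}
\|\Phi(v)\|^2=\frac{16h^2+(2c-10)h+c}{2(2h+1)}\,\|v\|^2+\|L_2^0v\|^2+\|\omega v\|^2.
\end{align*}
\end{Pro}

\begin{proof}
By \eqref{eq:stable}, $\Phi(v)\in N$. Since $L_1$ preserves the charge, $[L_1,L_{-2}^0]=3L_{-1}$. Together with $L_1L_{-1}^2v=(4h+2)L_{-1}v$, this gives $L_1\Phi(v)=0$. This proves the first assertion.

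It also shows that $\Phi(v)$ is orthogonal to $L_{-1}^2v$. As $\|L_{-1}^2v\|^2=4h(2h+1)\|v\|^2$, we get
\begin{align}\label{eq:a}
\|L_{-2}^0v\|^2=\|\Phi(v)\|^2+\frac{9h}{2h+1}\|v\|^2.
\end{align}

The charge-preserving part of the Virasoro relation is
\begin{align*}
[L_2^0,L_{-2}^0]+[L_2^-,L_{-2}^+]=4L_0+\frac c2.
\end{align*}
The vector $v$ is orthogonal to $\C\omega+P_+^2$, which contains $\omega P=L_{-2}^+P$. Hence $L_2^-v=0$. Pairing the relation with $v$ and using (U3), we obtain
\begin{align}\label{eq:b}
\|L_{-2}^0v\|^2-\|L_2^0v\|^2-\|\omega v\|^2=\Bigl(4h+\frac c2\Bigr)\|v\|^2.
\end{align}
The identity follows from \eqref{eq:a} and \eqref{eq:b}.
\end{proof}

\subsection{The dichotomy}

\begin{Th}\label{Th:main}
Let $V$ be a graded unitary vertex operator algebra of central charge $c$, and let $h_c$ be as in \eqref{eq:hc}. Exactly one of the following holds.
\begin{enumerate}
\item[(i)] The differential algebra $\gr V$ is generated by $\omega$ and $\bigoplus_{h\leq h_c}V_h$. The same finite-dimensional space strongly generates $V$.
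\item[(ii)] There exist $h$ and $R$ such that
\begin{align*}
0<\dim\Gen_{h,R}\leq\dim\Gen_{h+2,R}\leq\dim\Gen_{h+4,R}\leq\cdots.
\end{align*}
\end{enumerate}
In particular \textup{(i)} holds if, for each $R$, the dimension of $(P_+/P_+^2)_{h,R}$ is bounded as a function of $h$.
\end{Th}

\begin{proof}
The number $h_c$ is the larger root of $16h^2+(2c-10)h+c$. So by Proposition \ref{Pro:identity}, the map $\Phi$ is injective on $\Gen_{h,R}\cap\,\omega^\perp$ when $h>h_c$.

Suppose that one of these spaces is nonzero. Orthogonality to $\omega$ is automatic in weights greater than $2$. Hence (ii) holds, starting from the weight $h+2$.

Suppose that they are all zero. Then $P_h\subset P_+^2+\partial P_++\C\omega$ for all $h>h_c$, and the first assertion of (i) follows by induction on $h$. A monomial in $P$ differs from the corresponding normally ordered monomial in $V$ by terms of smaller charge. So the second assertion follows by induction on $R$.

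The two cases exclude each other because $\Gen$ is finite-dimensional in case (i). The last statement follows from \eqref{eq:count}.
\end{proof}

\begin{Rem}\label{Rem:sharp}
Free fields are graded unitary, see \S\ref{ss:hodge}. One pair of symplectic fermions has $c=-2$ and generators of weight $1=h_{-2}$, so the bound is attained. Case (ii) occurs for the fixed points of $-1$ on a $\beta\gamma$-system, where all the elements of charge one are indecomposable.

In terms of the four-dimensional central charge $c_{4d}=-c/12$, case (i) says that a generator of weight $h$ orthogonal to $\omega$ forces
\begin{align*}
c_{4d}\geq\frac{h(8h-5)}{6(2h+1)}.
\end{align*}
\end{Rem}

\section{Homology of current algebras}

The goal of this section is Theorem \ref{Th:local}, which will supply the hypothesis of Theorem \ref{Th:main}. Condition \eqref{eq:anomaly} is not used here. All $\g[z]$-modules are locally finite over $\g$.

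\subsection{A K\"unneth formula}

Put $\fa_m=z^m\g[z]$. We use the following consequence of the theorem of Garland and Lepowsky \cite{GL}.
\begin{itemize}
\item[(GL)] Each simple $\g$-module has finite multiplicity in the total homology $H_\bullet(\fa_1)$, and the trivial module occurs only in degree zero.
\end{itemize}

For a bounded complex $E$ of $\g[z]$-modules, let
\begin{align*}
\Ch(E)=\bigl(\Lambda^\bullet(\g[z]/\g)\otimes E\bigr)_\g
\end{align*}
be the total relative chain complex. The diagonal of $\g[z]$ induces a map
\begin{align}\label{eq:coproduct}
\Ch(E\otimes E')\to\Ch(E)\otimes\Ch(E').
\end{align}

\begin{Pro}[cf.\ \cite{Tel}]\label{Pro:Kunneth}
Let $x\in\C$, and let $E,E'$ be bounded complexes with finite-dimensional homology. Suppose that the homology of $E$ is killed by $(z-x)^k\g[z]$ for some $k$, and that of $E'$ by $f\g[z]$ for some $f\in\C[z]$ with $f(x)\neq0$. Then \eqref{eq:coproduct} is a quasi-isomorphism.
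\end{Pro}

\begin{proof}
We may assume that $x=0$ and that $G$ is simply connected. By truncation we may assume that $E$ and $E'$ are finite-dimensional modules. The composition factors of $E$ are killed by $\fa_1$, so $\Ch(E)$ has finite-dimensional homology by (GL).

Write $H(X)=H^\bullet(\g[z],\g;X)=H^\bullet(\fa_1;X)^\g$, computed with all multilinear cochains. After replacing $E$ and $E'$ by their duals, it suffices to show that the cup product
\begin{align*}
H(E)\otimes H(E')\to H(E\otimes E')
\end{align*}
is bijective.

Set $\widetilde H=\varinjlim_mH^\bullet(\fa_m;E')$. This is a $\g[z]$-module in which every vector is killed by some $\fa_m$. It is locally finite over $\g$, because each space of cochains involves only finitely many simple $\g$-modules. We claim that $\g[z]$ acts trivially on $\widetilde H$.

The module $E'$ integrates to the simply connected group $G(\C[z]/(f))$, and $z$ is invertible modulo $f$. So for each root $\alpha$ the element $t=\alpha^\vee(z)$ acts on $E'$, compatibly with its adjoint action on $\g[z,z^{-1}]$. Since $\Ad t^{\pm1}$ maps $\fa_{m+3}$ into $\fa_m$, the element $t$ acts invertibly on $\widetilde H$. This action satisfies $t\circ y=\Ad t(y)\circ t$ whenever $y$ and $\Ad t(y)$ both lie in $\g[z]$.

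Let $v\in\widetilde H$ be a nonzero vector of weight $\nu$, and let $e_{-\alpha}$ be a root vector. Then $t^jv$ has weight $\nu$, and
\begin{align*}
e_{-\alpha}\,t^jv=t^j(e_{-\alpha}z^{2j})v=0\qquad(j\gg0).
\end{align*}
Hence $\nu(\alpha^\vee)\leq0$. As this holds for all roots, $\nu=0$. So $\g$ acts trivially, and so does the ideal $\g[z]$ that it generates. This proves the claim.

Now take the Hochschild--Serre spectral sequences of the ideals $\fa_m\subset\fa_1$, pass to the limit in $m$, and take $\g$-invariants. By the claim we get a first quadrant spectral sequence
\begin{align*}
H_c^i(E)\otimes\widetilde H^j\Longrightarrow H^{i+j}(E\otimes E'),\qquad
H_c(E)=\varinjlim_mH^\bullet(\fa_1/\fa_m;E)^\g.
\end{align*}
By (GL), $H_c(\C)=H(\C)=\C$. The case $E=\C$ thus shows that the restriction $H(E')\to\widetilde H$ is bijective.

For general $E$, the second page is therefore spanned by products of permanent cycles. So the sequence degenerates, and the product $H_c(E)\otimes H(E')\to H(E\otimes E')$ is bijective. The case $E'=\C$ gives $H_c(E)=H(E)$, which finishes the proof.
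\end{proof}

\subsection{The Koszul complex of the moment map}\label{ss:koszul}

Let $M$ be a finite-dimensional symplectic $G$-module with quadratic moment map $\mu:M\to\g^*$. Let $\mathcal K$ be the Koszul complex over $\C[M_\infty]$ of the components of $\mu_\infty:M_\infty\to\g^*_\infty$. Put
\begin{align*}
\PP=H^\bullet(\g[z],\g;\mathcal K),
\end{align*}
where cochains are finite sums of cochains homogeneous for the degree in $z$.

The graded dual of $\mathcal K$ is
\begin{align*}
E=\bigoplus_{n\geq0}E_n,\qquad E_n=\bigoplus_{i+2k=n}S^i(M[z])\otimes\Lambda^k(\g^*[z]).
\end{align*}
This is the chain complex of the Lie superalgebra $(M\oplus\g^*)[z]$, in which $M$ is odd and the bracket is the polarization of $\mu$.

Let $H_n$ be the total homology of $\Ch(E_n)$. Then $\PP=\bigoplus_n\PP^{(n)}$, where $\PP^{(n)}$ is the graded dual of $H_n$. We have $\PP^{(0)}=\C$ by (GL), and we put $\PP_+=\bigoplus_{n>0}\PP^{(n)}$. The product of $\PP$ is dual to the maps
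\begin{align*}
\Delta_{n_1,n_2}:H_n\to H_{n_1}\otimes H_{n_2}\qquad(n_1+n_2=n)
\end{align*}
induced by the coproduct of $E$ and by \eqref{eq:coproduct}.

Let $S_n$ be the ring of symmetric polynomials in $n$ variables. Its closed points are the effective divisors of degree $n$ on the line. The summand of $E_n$ indexed by $(i,k)$ is the space of coinvariants of $\mathfrak S_i\times\mathfrak S_k$ in
\begin{align}\label{eq:summand}
M^{\otimes i}\otimes(\g^*)^{\otimes k}\otimes\mathrm{sgn}_k\otimes\C[z_1,\dots,z_i,w_1,\dots,w_k].
\end{align}
We let $S_n$ act by evaluation at the divisor $\sum_a[z_a]+2\sum_b[w_b]$. Then $E_n$ is a finitely generated $S_n$-module.

The $m$-th power sum acts as the derivation of $(M\oplus\g^*)[z]$ that is $z^m$ on $M[z]$ and $2z^m$ on $\g^*[z]$. Therefore $S_n$ commutes with the differential and with $\g[z]$. For the same reason the coproducts are linear over the inclusion $S_n\to S_{n_1}\otimes S_{n_2}$.

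\begin{Lem}\label{Lem:fg}
The $S_n$-module $H_n$ is finitely generated.
\end{Lem}

\begin{proof}
Filter $\Ch(E_n)$ by the $z$-degree of the factor $E_n$. The filtration is finite in each total $z$-degree. The associated graded of $H_n$ is thus an $S_n$-subquotient of $(H_\bullet(\fa_1)\otimes E_n)_\g$. Only finitely many simple $\g$-modules occur in $E_n$, so this module is finitely generated by (GL).
\end{proof}

\subsection{The support of the indecomposable classes}

\begin{Th}\label{Th:local}
For each $n$, the components of $(\PP_+/\PP_+^2)^{(n)}$ of given $z$-degree have bounded dimension.
\end{Th}

\begin{proof}
The graded dual of this space is the $S_n$-submodule
\begin{align*}
K_n=\bigcap_{n_1,n_2>0}\ker\Delta_{n_1,n_2}\subset H_n.
\end{align*}
It is finitely generated by Lemma \ref{Lem:fg}. A finitely generated graded module whose support has dimension at most one has a bounded Hilbert function. So it suffices to show that $K_n$ is supported on the line of divisors $n[x]$.

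Let $D$ be a divisor outside this line. Write $D=D_1+D_2$, where $D_1=n_1[x]$, the divisor $D_2$ has degree $n_2$ and does not contain $x$, and $n_1,n_2>0$. Put $S'=S_{n_1}\otimes S_{n_2}$. It is free over $S_n$, and \'etale at the point $p=(D_1,D_2)$.

The coproduct
\begin{align*}
\varphi:S'\otimes_{S_n}E_n\to E_{n_1}\otimes E_{n_2}
\end{align*}
is an isomorphism at $p$. Indeed, the completion of \eqref{eq:summand} at $D$ is a product over the points $(z_a,w_b)$ lying above $D$. Each such point divides the variables into those equal to $x$ and the others. The coproduct is a sum over all divisions of the variables into two sets, and only this division survives at $p$.

Let $\kappa_i$ be the Koszul resolution over $S_{n_i}$ of the point $D_i$. The complex $\kappa_i\otimes_{S_{n_i}}E_{n_i}$ is bounded with finite-dimensional homology. Let $f_i$ be the monic polynomial with divisor $D_i$. We claim that $f_i\g[z]$ kills this homology. Let $e_j\in S_{n_i}$ be the elementary symmetric functions. Every variable in \eqref{eq:summand} is a root of $\sum_j(-1)^je_jz^{n_i-j}$, so
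\begin{align*}
\sum_j(-1)^je_j\cdot(yz^{n_i-j+l})=0\quad\text{on }E_{n_i}\qquad(y\in\g,\ l\geq0).
\end{align*}
As $e_j$ acts on the homology by the scalar $e_j(D_i)$, the claim follows.

Consider the composition
\begin{align*}
S'\otimes_{S_n}\Ch(E_n)\to\Ch(E_{n_1}\otimes E_{n_2})\to\Ch(E_{n_1})\otimes\Ch(E_{n_2}),
\end{align*}
and tensor it over $S'$ with $\kappa_1\otimes\kappa_2$. The first arrow becomes a quasi-isomorphism because $\varphi$ is an isomorphism at $p$. The second becomes one by Proposition \ref{Pro:Kunneth}.

The cone of the composition has finitely generated total homology by Lemma \ref{Lem:fg}. By Nakayama's lemma, applied in the lowest nonvanishing degree, it is acyclic at $p$. Thus $S'\otimes_{S_n}H_n\to H_{n_1}\otimes H_{n_2}$ is injective at $p$. By flatness, $K_n$ vanishes at $D$.
\end{proof}

\section{BRST reductions of $\beta\gamma$-systems and their generators}

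In this section we prove Theorem \ref{Th:gauge}. From now on $(M,\Omega)$ is a symplectic $G$-module satisfying \eqref{eq:anomaly}.

\subsection{The BRST complex}

Let $K\subset G$ be a maximal compact subgroup, and $\{x_a\}$ an orthonormal basis of its Lie algebra for an invariant inner product. The structure constants $f_{abc}$ are real and totally antisymmetric. Let $\{v_i\}$ and $\{v^i\}$ be bases of $M$ with $\Omega(v^i,v_j)=\delta_{ij}$.

The $\beta\gamma$-system has even generators $q(v)$, $v\in M$, of weight $\frac12$. The ghosts $\psi^a$ and $\psi^{*a}$ are odd of weights $1$ and $0$. Their modes satisfy
\begin{align*}
[q_r(v),q_s(w)]=\Omega(v,w)\delta_{r+s,0},\qquad\{\psi^a_m,\psi^{*b}_n\}=\delta_{ab}\delta_{m+n,0}.
\end{align*}
With the currents $J^a=\frac12\sum_i{:}q(x_av_i)q(v^i){:}$, put
\begin{align}\label{eq:Q}
Q=\sum J^a_{-n}\psi^{*a}_n-\frac12\sum_{m+n+l=0}f_{abc}\,{:}\psi^{*a}_m\psi^{*b}_n\psi^c_l{:}.
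\end{align}
Condition \eqref{eq:anomaly} says that $Q^2=0$.

Let $\F$ be the vertex algebra generated by the $q(v)$ and the symplectic fermions $\eta^{+a}=\psi^a$ and $\eta^{-a}=\partial\psi^{*a}$. The relative BRST complex is $C=\F^G$, and
\begin{align*}
V(G,M)=H^\bullet(C,Q),
\end{align*}
see \cite{FGZ,BLL}. The terms of \eqref{eq:Q} containing a ghost zero mode vanish on $C$, and we drop them. The conformal vector and the central charge are
\begin{align*}
\omega=\frac12\sum_i{:}\partial q(v_i)\,q(v^i){:}+\sum_a{:}\eta^{-a}\eta^{+a}{:},\qquad c=-\frac12\dim M-2\dim G.
\end{align*}

We identify $\F$ with the free commutative algebra on the creation operators, and give each of them charge $\frac12$. Then (U1) holds by Wick's theorem, and (U2) is clear.

Write $Q=d+\delta$, where $d$ consists of the terms with one annihilation operator and $\delta$ of those with two. They change the charge by $\frac12$ and $-\frac12$, and $d$ is a derivation of the commutative algebra $\F$. Reading off its terms, we see that $(C,d)$ is the complex of \S\ref{ss:koszul}. For $r,n>0$, the $q_{-r}(v)$ are the coordinates on $M_\infty$, the $\psi^a_{-n}$ are the Koszul generators for the equations $J^a_{-n}\1$, and the $\psi^{*a}_{-n}$ are the cochains of $\fa_1$. Hence
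\begin{align}\label{eq:classical}
H^\bullet(C,d)=\PP.
\end{align}

\subsection{The K\"ahler identities}\label{ss:hodge}

The results of this subsection are due to Beem and Garner \cite{BG}.

Choose a $K$-equivariant antilinear map $\jj$ on $M$ such that
\begin{align*}
\jj^2=-1,\qquad\Omega(\jj v,\jj w)=\overline{\Omega(v,w)},\qquad\Omega(\jj v,v)>0\quad(v\neq0).
\end{align*}
Extend it to all generating fields by $\jj\eta^{-a}=\eta^{+a}$ and $\jj\eta^{+a}=-\eta^{-a}$. There is a positive definite form on $\F$ such that, for every generating field $\phi$ and $n>0$,
\begin{align*}
(\phi_{-n})^\dagger=(\jj\phi)_n,\qquad(\phi_n)^\dagger=-(\jj\phi)_{-n}.
\end{align*}

Let $\theta$ be the antilinear operation on normally ordered monomials that reverses the order and replaces $\phi_n$ by $(\jj\phi)_{-n}$. A monomial $X$ with $s$ annihilation operators satisfies
\begin{align}\label{eq:adjoint}
X^\dagger=(-1)^s\theta(X).
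\end{align}
The bases $\{\jj v_i\}$ and $\{\jj v^i\}$ are again dual, so $\theta(J^a_n)=J^a_{-n}$. From
\begin{align*}
L_n=\frac14\sum_{r+s=n}(s-r)\,{:}q_r(v_i)q_s(v^i){:}+\sum_{r+s=n}{:}\eta^{-a}_r\eta^{+a}_s{:}
\end{align*}
we get $\theta(L_n)=-L_{-n}$. By \eqref{eq:adjoint}, condition (U3) holds on $\F$, and hence on $C$.

The group $SL_2$ acts on $\F$ by rotating $\eta^+$ and $\eta^-$. Let $\sigma$ be the element with $\sigma\eta^-=\eta^+$ and $\sigma\eta^+=-\eta^-$. A prime will denote conjugation by $\sigma$.

\begin{Pro}\label{Pro:Kahler}
On $C$ we have $Q=d-d'^\dagger$ and
\begin{align*}
d^2=d'^2=\{d,d'\}=\{d,d'^\dagger\}=0,\qquad\{d,d^\dagger\}=\{d',d'^\dagger\}=\tfrac12\{Q,Q^\dagger\}.
\end{align*}
\end{Pro}

\begin{proof}
Since $\eta^-_n=-n\psi^*_n$, the operation $\sigma^{-1}\theta$ reverses the order and sends $J_n$, $\psi_n$, $\psi^*_n$ to $J_{-n}$, $\psi_{-n}$, $-\psi^*_{-n}$. It therefore sends $Q$ to $-Q$, that is, $\theta(Q)=-Q'$. By \eqref{eq:adjoint}, $d^\dagger=\delta'$ and $\delta^\dagger=-d'$. So
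\begin{align*}
Q=d-d'^\dagger,\qquad Q'=d'+d^\dagger.
\end{align*}

Let $e\in\mathfrak{sl}_2$ send $\eta^+$ to $\eta^-$ and $\eta^-$ to $0$. Then
\begin{align*}
[e,Q]=\frac12\sum_{m+n+l=0}l\,f_{abc}\psi^{*a}_m\psi^{*b}_n\psi^{*c}_l=0,
\end{align*}
because $\sum f_{abc}\psi^{*a}_m\psi^{*b}_n\psi^{*c}_l$ is symmetric in $m,n,l$. Thus $Q$ is a highest weight vector of weight one. So $Q'$ and $Q+Q'$ are conjugate to $Q$ under $SL_2$, and $Q^2=Q'^2=\{Q,Q'\}=0$. Separating these relations by charge gives the stated identities.
\end{proof}

Let $\Hh\subset C$ be the kernel of $\{d,d^\dagger\}$, and $\pi:C\to\Hh$ the orthogonal projection. It preserves weight and charge.

\begin{Co}\label{Co:unitary}
The algebra $V(G,M)$ is graded unitary, and $\gr V(G,M)\cong\PP$ as differential algebras.
\end{Co}

\begin{proof}
The weight spaces of $C$ are finite-dimensional. So by Proposition \ref{Pro:Kahler}, the map $\pi$ identifies both $H^\bullet(C,Q)$ and $H^\bullet(C,d)$ with $\Hh$. On $\Hh$ the vertex algebra products are $\pi(a_{(n)}b)$, the conformal vector is $\pi\omega$, and the Virasoro operators are $\pi L_n\pi$. Hence (U1)--(U3) are inherited from $C$. The product of $\gr V(G,M)$ is $\pi(ab)$, which is the product of $H^\bullet(C,d)$. Now use \eqref{eq:classical}.
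\end{proof}

\subsection{Finite generation}

\begin{Th}\label{Th:gauge}
Let $G$ be a connected semisimple group and $M$ a symplectic $G$-module satisfying \eqref{eq:anomaly}. The differential algebra $\PP=\gr V(G,M)$ is generated by $\omega$ and finitely many elements of weight at most
\begin{align*}
h_c<\frac98+\frac{\dim M}{16}+\frac{\dim G}{4}.
\end{align*}
These elements strongly generate $V(G,M)$.
\end{Th}

\begin{proof}
An element of $\PP^{(n)}$ of $z$-degree $j$ has weight $j+n/2$. The elements of charge $R$ lie in $\bigoplus_{n\leq4R}\PP^{(n)}$. So by Theorem \ref{Th:local}, the dimension of $(\PP_+/\PP_+^2)_{h,R}$ is bounded for each $R$. Apply Corollary \ref{Co:unitary} and Theorem \ref{Th:main}.
\end{proof}

\subsection{Applications to invariant theory}

In $\F$ we have $h\geq R$, with equality only on the polynomials in the $q_{-1/2}(v)$, which form $\C[M]$. The part of $\PP$ with $h=R$ is therefore $\C[Y]^G$, where $Y=\mu^{-1}(0)$. Projection onto this part is a surjective homomorphism
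\begin{align}\label{eq:higgs}
\PP\to\C[Y]^G
\end{align}
which kills $\omega$ and $\partial\PP$.

\begin{Co}\label{Co:invariants}
\begin{enumerate}
\item[(i)] The ring $\C[Y]^G$ is generated in degrees less than $\frac94+\frac18\dim M+\frac12\dim G$.
\item[(ii)] For every semisimple $\g$, the differential algebra $H^\bullet(\g\otimes\C[z]\otimes\Lambda[\theta_1,\theta_2],\g)$ is generated in weights less than $(9+3\dim\g)/8$.
\item[(iii)] Let $U$ be a submodule of a $G$-module whose trace form is the Killing form. Then $H^\bullet(\g[z],\g;\C[U_\infty])$ and $\C[U_\infty]^{G_\infty}$ are finitely generated differential algebras.
\end{enumerate}
\end{Co}

\begin{proof}
(i) This follows from \eqref{eq:higgs}, since the degree is twice the weight.

(ii) This is the case $M=\g\otimes\C^2$, for which $c=-3\dim\g$.

(iii) Let $U\oplus W$ be the given module, and take $M=U\oplus W\oplus U^*\oplus W^*$. Define a grading of $C$ as follows. The coordinates on $U_\infty$ and the $\psi^*$ have degree $0$. The coordinates on $(W\oplus W^*)_\infty$ have degree $1$. The coordinates on $U^*_\infty$ and the $\psi$ have degree $2$.

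This grading is nonnegative and is preserved by $d$ and $\partial$. So the degree zero part $H^\bullet(\g[z],\g;\C[U_\infty])$ of $\PP$ is a quotient differential algebra. In turn, its part of cohomological degree zero is the quotient $\C[U_\infty]^{G_\infty}$.
\end{proof}

For earlier results on the rings $\C[U_\infty]^{G_\infty}$, see \cite{LSS}.

\section{The spectrum of $\gr V(G,M)$ and the associated variety}

In this section we combine the formality of $(C,d)$ with Theorem \ref{Th:gauge}.

\subsection{A Nullstellensatz}

Setting the ghosts equal to zero and restricting to $Y_\infty$ gives a homomorphism
\begin{align*}
\rho:\PP\to\C[Y_\infty]^{G_\infty}.
\end{align*}

\begin{Th}\label{Th:null}
Let $I\subset\PP$ be an ideal generated by even elements, and let $a\in\PP$ be even. Suppose that $\rho(a)$ vanishes at every arc in $Y$ at which $\rho(I)$ vanishes. Then a power of $a$ lies in $I$. In particular $Y_\infty\to\Spec\PP$ is surjective on closed points.
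\end{Th}

\begin{proof}
Let $Z=\ker d'$, a subalgebra of $C$. By Proposition \ref{Pro:Kahler}, the operators $d,d',d^\dagger,d'^\dagger$ generate a Clifford algebra on each eigenspace of $\{d,d^\dagger\}$ with nonzero eigenvalue. So $\Hh^\perp$ is a direct sum of four-dimensional spaces with bases $u,du,d'u,dd'u$. It follows that $Z=\Hh\oplus d'C$, and that
\begin{align}\label{eq:formal}
(C,d)\longleftarrow(Z,d)\overset{\pi}{\longrightarrow}(\PP,0)
\end{align}
are quasi-isomorphisms. They are algebra homomorphisms, since $d'C$ is an ideal of $Z$.

We represent elements of $\PP$ by elements of $\Hh$. Hilbert's Nullstellensatz holds for countably generated $\C$-algebras. Hence there are $k$ and even elements $b_1,\dots,b_m\in I$ such that
\begin{align*}
a^k\equiv\sum_ib_iu_i+\sum_{s,n}(J^s_{-n}\1)\,w_{s,n}
\end{align*}
modulo the ghosts, with finitely many $u_i,w_{s,n}\in\C[M_\infty]$.

Adjoin odd $G$-invariant variables $\xi_1,\dots,\xi_m$, and extend $d$ to a derivation $D$ by $D\xi_i=b_i$. Let $y\in C[\xi]$ be the $G$-invariant component of
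\begin{align*}
\sum_i\xi_iu_i+\sum_{s,n}\psi^s_{-n}w_{s,n}.
\end{align*}
Then $a^k-Dy$ lies in the ideal generated by the odd variables. It involves only finitely many of them, so it is nilpotent. As $Da=0$, some power $a^l$ is $D$-exact in $C[\xi]$.

Filtering by the degree in $\xi$, we see from \eqref{eq:formal} that $Z[\xi]\to C[\xi]$ is a quasi-isomorphism. So $a^l$ is already $D$-exact in $Z[\xi]$. Applying $\pi$ and setting $\xi=0$ gives $a^l\in\sum_ib_i\PP$.

For the last assertion, take $a=1$ and let $I$ be generated by the even part of a maximal ideal.
\end{proof}

\subsection{Arcs with constant invariants}

\begin{Lem}\label{Lem:arcs}
Let $y$ be an arc in $Y$ whose image in $M\git G$ is constant. Then the closure of $G_\infty y$ contains a constant arc.
\end{Lem}

\begin{proof}
Let $O\subset M$ be the closed orbit above the image of $y$, and put $F=\C((z))$. Over $\overline F$, the closure of the orbit of $y$ contains $O$. By Kempf's Hilbert--Mumford theorem over perfect fields \cite[\S4]{Kem}, there is a cocharacter $\lambda$ defined over $F$ such that $\lim_{t\to0}\lambda(t)y\in O(F)$.

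Write $\lambda=g\lambda_0g^{-1}$, with $g\in G(F)$ and $\lambda_0$ defined over $\C$. By the I\-wa\-sa\-wa decomposition, $g=kp$ with $k\in G[[z]]$ and $p$ in the parabolic subgroup of $G(F)$ attached to $\lambda_0$. Then
\begin{align*}
y_0=\lim_{t\to0}\lambda_0(t)k^{-1}y=\lim_{t\to0}\bigl(\lambda_0(t)p\lambda_0(t)^{-1}\bigr)\,g^{-1}\lambda(t)y
\end{align*}
exists and lies in $O(F)$.

It is the component of $k^{-1}y$ of $\lambda_0$-weight zero, so it also lies in $M[[z]]$. Since $O$ is closed, $y_0$ is an arc in $O$. The orbit map $G\to O$ is smooth, so $y_0$ is $G_\infty$-conjugate to the constant arc $y_0(0)$.
\end{proof}

\subsection{The associated variety}

\begin{Co}\label{Co:variety}
The algebra $\PP/(\partial\PP)\PP$ is finitely generated, and its reduced spectrum is $Y\git G$. Moreover $X_{V(G,M)}\cong Y\git G$ as reduced Poisson varieties.
\end{Co}

\begin{proof}
Finite generation follows from Theorem \ref{Th:gauge}. Let $a\in\PP_{h,R}$ be even with $h>R$. Every monomial of $\rho(a)$ contains a derivative, so $\rho(a)$ vanishes on constant arcs.

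An arc at which $\rho(\partial\PP)$ vanishes has constant image in $M\git G$. By Lemma \ref{Lem:arcs} and invariance, $\rho(a)$ vanishes at it. So $a$ is nilpotent modulo $\partial\PP$ by Theorem \ref{Th:null}. Odd elements are nilpotent in any case. With \eqref{eq:higgs}, this proves the first assertion.

By finite generation there is now an $s$ such that
\begin{align*}
\PP_{h,R}\subset(\partial\PP)\PP\qquad(h-R\geq s).
\end{align*}
Put $V=V(G,M)$. By induction on $R$, we get $V_{h,R}\subset C_2(V)$ for $h-R\geq s$.

Let $\Gamma=\bigoplus_{h>R}V_{h,R}$. It contains $C_2(V)$. By (U1), its image in $R_V$ is a Poisson ideal, and a product of $2s$ or more of its elements lies in $C_2(V)$. So this ideal is nilpotent.

The quotient $V/\Gamma$ is $\C[Y]^G$. Its bracket is given by single Wick contractions, which is the bracket induced by $\Omega$. This proves the second assertion.
\end{proof}

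\end{document}
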